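\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,yhmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\wD}{\wideparen{\mathcal{D}}}
\newcommand{\fam}{\mathrm{fam}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
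\newcommand{\Lot}{\otimes^{\mathbb{L}}}
\newcommand{\RsHom}{\mathrm{R}\mathcal{H}om}
\newcommand{\Rlim}{\mathrm{R}\!\varprojlim}
\newcommand{\be}{\begin{enumerate}[{(}a{)}]}
\newcommand{\ee}{\end{enumerate}}
\let\le=\leqslant \let\leq=\leqslant
\let\ge=\geqslant \let\geq=\geqslant

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{facts}[defn]{Facts}
\newtheorem{rmks}[defn]{Remarks}

\begin{document}

\title[A Riemann--Hilbert equivalence]{A Riemann--Hilbert equivalence for coadmissible modules on rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth rigid analytic space over a non-Archimedean field $K$ of characteristic zero. We consider the site of open subsets of $X$ moving in affinoid families. For every $K$, the derived bounded endomorphisms of its structure sheaf are the infinite order differential operators $\wD$. When $K$ is discretely valued or of mixed characteristic, we prove that the solution functor is an anti-equivalence between coadmissible complexes of $\wD$-modules and a category defined without reference to differential operators: the complexes of sheaves whose cohomology on discs is computed by Banach modules, commutes with base change, and has compact restriction maps. We also show that this category is stable under proper direct images.
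\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Ishimura \cite{Ish}, every continuous endomorphism of the sheaf of holomorphic functions on a complex manifold is a differential operator of infinite order. Prosmans and Schneiders \cite{PS} showed that there are no higher endomorphisms. They deduced by Morita theory that a perfect complex of $\D^\infty$-modules can be recovered from its solutions, provided that their topology is remembered. Ardakov and Ben-Bassat \cite{ABB} examined the first step of this programme for the sheaf $\wD$ of Ardakov and Wadsley \cite{AW1}. They found that Ishimura's theorem holds for all smooth rigid spaces over $K$ exactly when $K$ is algebraically closed with uncountable residue field, which excludes both $\mathbb{Q}_p$ and $\mathbb{C}_p$. They left two problems: to find a setting in which the restriction on $K$ disappears, and to obtain a non-Archimedean Riemann--Hilbert correspondence as a derived Morita equivalence.

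In this article we solve both problems, and we determine which sheaves occur as solutions. The open subsets of $X$ are replaced by open subsets $U\subset X\times S$, where $S$ is an affinoid space of parameters, and the constants $K$ are replaced by $\O(S)$. On the resulting site the derived form of Ishimura's theorem holds for every $K$ of characteristic zero (Theorem \ref{Endo}). Our main result (Theorem \ref{Main}) is that the solution functor is an \emph{anti-equivalence} from coadmissible complexes of $\wD$-modules to what we call \emph{Montel complexes}. The essential condition on such a complex is that restriction from a disc to a smaller concentric disc be a compact operator. For a constructible sheaf on a manifold this restriction has finite rank, so the Montel condition plays the part of constructibility. Finally, Montel complexes are preserved by all proper direct images (Theorem \ref{Proper}). For the last two theorems $K$ may be any field over which the basic theory of coadmissible modules is available, for example $\mathbb{Q}_p$, $\mathbb{C}_p$ or $\mathbb{C}((t))$.

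An example explains the role of the parameters. When $|\lambda|$ is large, the equation $f'=\lambda f$ on the unit disc $X$ has non-zero solutions only on small discs, and the rigid site does not relate the solutions on two disjoint ones. If the centre $s$ of the disc is allowed to move, then $\exp(\lambda(x-s))$ is a single solution on the tube $|x-s|\le\varepsilon$, over the connected base $S=X$.

The closest earlier results are fully faithful embeddings. Over a discretely valued $p$-adic field with perfect residue field, Wiersig \cite{W1} replaced $\O$ by an overconvergent period sheaf on the pro-\'etale site. He computed its derived endomorphisms and proved that the associated solution functor is fully faithful on Bode's $\C$-complexes \cite{Bo1}; see \cite{W2} for operators of finite order. Rodr\'iguez Camargo \cite{RC} introduced the analytic de Rham stack, and Soor \cite{Soor} embedded $\C$-complexes in the quasi-coherent sheaves on a stack of this kind. Our site may be viewed as an elementary substitute for that stack, and Theorem \ref{Endo} and the full faithfulness in Theorem \ref{Main} are close in spirit to these works. The main new point is the description of the essential image, which to our knowledge was not available for any of these functors. Bode proved that $\C$-complexes are stable under projective direct images, and suggested in the introduction to \cite{Bo1} that the proper case should hold as well. Solution sheaves with parameters are familiar in complex geometry; see for example \cite{MFS}.

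The proof of essential surjectivity uses the exponential $\exp(z\cdot\partial)$ of the example, with the operator $\partial$ in place of the scalar $\lambda$. With its help we factor the identity map of each Banach completion of the module we are looking for through restriction maps of the given sheaf. The identity is then compact, and finiteness follows as in the theorems of Cartan--Serre and Kiehl \cite{Kie}.

\section{Background}

Throughout, $K$ is a complete, non-trivially valued, non-Archimedean field of characteristic zero, and rigid spaces are separated. The space $X$ is smooth of pure dimension $d$, and $\mathbb{D}^d$ is the closed unit polydisc. We fix $\pi\in K$ with $0<|\pi|<1$, and an integer $c\ge1$ such that
\begin{equation}\label{fact}
\pi^{c|\alpha|}/\alpha!\to0\quad\text{as }|\alpha|\to\infty;
\end{equation}
see \cite[Lemma 4.8]{ABB}. Derived categories are unbounded, and are regarded as stable $\infty$-categories when we form limits and colimits in them.

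\subsection{Sheaves of Banach spaces}\label{Sheaves}
Let $c_0$ be the space of null sequences in $K$. A Banach space is of \emph{countable type} if it has a dense subspace of at most countable dimension; affinoid algebras have this property. Such a space is isomorphic to $c_0$ or to some $K^r$, and its closed subspaces are complemented \cite[\S\S2.7--2.8]{BGR}.

Let $\V$ be the category of additive contravariant functors from Banach spaces of countable type to abelian groups. Equivalently, $\V$ is the category of right modules over the ring $\End(c_0)$. It is the countable type variant of the left heart of ind-Banach spaces \cite{Sch}. By the Yoneda embedding, the Banach spaces of countable type are the finitely generated projective objects of $\V$, and the morphisms between them are the bounded linear maps. An exact complex of such spaces splits, so it is exact in $\V$.

The completed tensor product extends by colimits to a closed symmetric monoidal structure on $\V$. The object $c_0$ is flat. Indeed, every object is a filtered colimit of cokernels of injections between Banach spaces of countable type, and an injection remains injective on null sequences. We write $\hot$ for \emph{derived} tensor products of modules in $\V$, and $\RHom^b$ for their derived morphisms. The symbols $\otimes$ and $\Lot$ refer to abstract rings.

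Let $R$ be a presheaf of algebras in $\V$ on a site. The $\V$-valued sheaves of $R$-modules form a Grothendieck abelian category. We identify an object $F$ of its derived category with its presheaf of derived sections, and write $F(a)$ for $\mathrm{R}\Gamma(a,F)$. This identification is fully faithful. The complexes of presheaves so obtained are said to \emph{satisfy descent}; they form the right orthogonal of the complexes whose sheafification is acyclic. Morphisms between complexes of presheaves are computed by the bar construction:
\begin{equation}\label{bar}
\RHom^b_R(P,G)=\Tot\prod_{a_0\to\cdots\to a_k}\RHom^b_{R(a_k)}(P(a_k),G(a_0)).
\end{equation}
The same conventions and formula apply to abstract rings and modules. The cohomological dimension of an affinoid $T$ is at most $\dim T$ \cite[\S2.5]{dJvdP}. Hence its hypercohomology spectral sequences converge, and $\mathrm{R}\Gamma(T,-)$ commutes with filtered colimits of unbounded complexes.

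\subsection{Compact morphisms}
Let $B$ be a Banach algebra of countable type, not necessarily commutative. A \emph{projective Banach module} is a direct summand of $B\hot c_0$. An object of the derived category of $B$-modules in $\V$ is a \emph{Banach complex} if it is isomorphic to a bounded complex of projective Banach modules. Banach complexes form the thick subcategory generated by $B\hot c_0$, and this is the bounded homotopy category of projective Banach modules. A Banach complex is \emph{perfect} if it lies in the thick subcategory generated by $B$.

A map between projective Banach modules is \emph{compact} if it is a limit, in the operator norm, of maps which factor through modules $B^r$. The compact maps form an ideal. Passing to the quotient by this ideal gives an additive functor, and hence a triangulated functor $\kappa$ between bounded homotopy categories.

\begin{defn}
A morphism $\varphi$ of Banach complexes is \emph{compact} if $\kappa(\varphi)=0$.
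\end{defn}

For example, a chain map with compact components is compact. Extension of scalars along a bounded homomorphism preserves Banach complexes and compact morphisms.

\subsection{Coadmissible modules}
A \emph{chart} is an affinoid open subspace $W\subset X$ which admits an \'etale morphism $x:W\to\mathbb{A}^d$. We use the same coordinates $x$ on affinoid subdomains of $W$. Let $\partial_1,\dots,\partial_d$ be the corresponding vector fields. For large $n$,
\[D_n(W):=\Big\{\sum_{\alpha\in\mathbb{N}^d}a_\alpha\partial^\alpha : a_\alpha\in\O(W),\ \pi^{-n|\alpha|}a_\alpha\to0\Big\}\]
is a Banach algebra of countable type, and $\wD(W)=\varprojlim D_n(W)$ by \cite[Lemma 3.4]{ABB}. Other coordinates give a pro-isomorphic tower. \emph{Transposition}, which fixes functions and sends $\partial_i$ to $-\partial_i$, is an anti-automorphism of $D_n(W)$. In particular $D_n(W)$ is a topologically free $\O(W)$-module on either side.

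A $\wD(W)$-module is \emph{coadmissible} if it has the form $M=\varprojlim M_n$, where $M_n$ is finitely generated over $D_n(W)$ and $D_n(W)\otimes_{D_{n+1}(W)}M_{n+1}\cong M_n$. We need the following foundational results.

\begin{facts}\label{Facts} Let $V$ be an affinoid subdomain of a chart $W$.
\be
\item For large $n$, the ring $D_n(W)$ is Noetherian, and the homomorphisms $D_{n+1}(W)\to D_n(W)\to D_n(V)$ are flat on both sides.
\item The rule $\Loc(M)(V)=\varprojlim D_n(V)\otimes_{\wD(W)}M$ defines an equivalence between coadmissible $\wD(W)$-modules and coadmissible sheaves on $W$, that is, sheaves which are locally of this form. These sheaves have no higher cohomology on $V$.
\ee
\end{facts}

These are proved in \cite{AW1} for discretely valued $K$, and in \cite[\S4]{Ard} and \cite[\S\S2,~6]{Bo1} in mixed characteristic. \textbf{Whenever coadmissible modules are involved, we assume that $K$ is of one of these two kinds.} The assumption is used only through Facts \ref{Facts}. By (a) and \cite[\S3]{ST}, the ring $D_n(W)$ is flat over $\wD(W)$, and a coadmissible module satisfies $D_n(W)\otimes_{\wD(W)}M=M_n$ and $\varprojlim^1M_n=0$.

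\begin{defn}
An object $\M$ of the derived category of sheaves of $\wD_X$-modules is a \emph{$\C$-complex} if its cohomology sheaves are coadmissible and if, for each chart $W$ and each large $n$, the module $D_n(W)\otimes_{\wD(W)}H^j(\M)(W)$ vanishes for all but finitely many $j$.
\end{defn}

The notion is due to Bode \cite{Bo1}, who formulates it for bornological sheaves; our $\wD$-modules are abstract. The bounded $\C$-complexes are just the bounded complexes with coadmissible cohomology.

\section{Differential equations as sheaves of solutions}

\begin{defn}
A \emph{family} in $X$ is a pair $(S,U)$, where $S$ is a $K$-affinoid space and $U$ is an affinoid subdomain of $W\times S$ for some chart $W$. A morphism $(S',U')\to(S,U)$ is a morphism $s:S'\to S$ such that $(1\times s)(U')\subset U$. A finite collection $\{(S_i,U_i)\to(S,U)\}$ is a \emph{covering} if $U$ has a finite affinoid covering, over each member of which one of the maps $U_i\to U$ has a section. We denote the resulting site by $X_{\fam}$.
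\end{defn}

Fibre products are given by $(S_1\times_SS_2,U_1\times_UU_2)$, so the axioms of a site hold. We have two presheaves of Banach algebras, the constants and the functions:
\[\sK(S,U):=\O(S),\qquad \sO(S,U):=\O(U).\]
Lemma \ref{Germs} will show that $\sO$ satisfies descent. Let $\mathrm{D}(X_{\fam})$ be the derived category of $\V$-valued sheaves of $\sK$-modules. A \emph{local system} is a sheaf which is locally isomorphic to the sheafification of $\sK^r$ for some $r$.

The functor $W\mapsto(\Sp K,W)$ on charts defines a morphism of topoi $\nu:X_{\fam}\to X$, and the localisation of $X_{\fam}$ at $(\Sp K,W)$ is $W_{\fam}$. If $U\subset W\times S$, the $\partial_i$ act on $\O(U)$ by bounded $\O(S)$-linear derivations. So every series in $\wD(W)$ converges to a bounded $\O(S)$-linear operator on $\O(U)$, and $\nu^{-1}\wD$ acts on the $\sK$-module $\sO$. We define
\[\Sol(\M):=\RsHom_{\nu^{-1}\wD}(\nu^{-1}\M,\sO),\qquad \Rec(F):=\mathrm{R}\nu_*\RsHom^b_{\sK}(F,\sO).\]
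Thus $\Sol(\M)$ is an object of $\mathrm{D}(X_{\fam})$, and $\Rec(F)$ is a complex of abstract $\wD$-modules. Evaluation gives natural morphisms
\begin{equation}\label{units}
\M\to\Rec\Sol(\M),\qquad F\to\Sol\Rec(F).
\end{equation}

\begin{thm}\label{Endo}
For every $K$ and every smooth $X$, the action of $\wD$ on $\sO$ induces an isomorphism
\[\wD_X\xrightarrow{\ \sim\ }\mathrm{R}\nu_*\RsHom^b_{\sK}(\sO,\sO).\]
\end{thm}

A \emph{family of discs} is a family $(S,U)$ together with an $S$-isomorphism $U\cong S\times\mathbb{D}^d$. Its \emph{shrinking} is the family of discs $(S,U')$ obtained by replacing $\mathbb{D}^d$ with the polydisc of radius $|\pi|$.

\begin{defn}\label{Montel}
An object $F$ of $\mathrm{D}(X_{\fam})$ is a \emph{Montel complex} if, for every family of discs $(S,U)$,
\begin{enumerate}[(i)]
\item $F(S,U)$ is a Banach complex over $\O(S)$,
\item $\O(T)\hot_{\O(S)}F(S,U)\to F(T,U\times_ST)$ is an isomorphism for every morphism of affinoids $T\to S$,
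\item the restriction $F(S,U)\to F(S,U')$ to the shrinking is compact.
\end{enumerate}
\end{defn}

We can now state the main theorem. Its two halves are Propositions \ref{FF} and \ref{ES}.

\begin{thm}\label{Main}
The functors $\Sol$ and $\Rec$ are mutually inverse equivalences
\[\{\C\text{-complexes of }\wD_X\text{-modules}\}^{\mathrm{op}}\ \simeq\ \{\text{Montel complexes on }X_{\fam}\}.\]
Under this equivalence
\be
\item bounded complexes with coadmissible cohomology correspond to bounded Montel complexes,
\item vector bundles with integrable connection correspond to local systems, and every local system occurs.
\ee
\end{thm}

A morphism $f:X\to Y$ pulls a family $(S,U)$ back to $(S,X\times_YU)$, which is a union of families with base $S$. This operation preserves finite limits and coverings. It therefore gives a morphism of topoi $X_{\fam}\to Y_{\fam}$, with $(\mathrm{R}f_*F)(S,U)=F(S,X\times_YU)$.

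\begin{thm}\label{Proper}
Let $f:X\to Y$ be a proper morphism of smooth rigid spaces. Then $\mathrm{R}f_*$ preserves Montel complexes. Hence every $\C$-complex $\M$ on $X$ determines a $\C$-complex $\M'$ on $Y$ with $\Sol(\M')\cong\mathrm{R}f_*\Sol(\M)$. For the charts $W$ in a suitable admissible covering of $Y$, and for large $n$,
\[\RHom_{\wD(W)}\big(\M'(W),D_n(W)\big)\cong\RHom_{\wD}\big(\M|_{f^{-1}W},\ \O_{f^{-1}W}\hot_{\O(W)}D_n(W)\big).\]
\end{thm}

\begin{rmks}
\be
\item The inverse functor is explicit. By Proposition \ref{Dual}, for a Montel complex $F$ and a chart $W$ we have
\[\Rec(F)(W)=\RHom^b_{\O(W)}\big(\varinjlim F(W,U),\O(W)\big),\]
where $U$ runs over the affinoid subdomains of $W\times W$ containing the diagonal. Coadmissible modules correspond to the Montel complexes for which these duals are concentrated in degree zero.
\item Theorem \ref{Endo} shows that a bounded endomorphism of $\O_X$ is a differential operator if and only if it extends to families. This accounts for the counterexamples in \cite{ABB}.
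\item The last sheaf in Theorem \ref{Proper} is the transfer bimodule of $f$ at level $n$. So the formula says, one level at a time, that the dual of $\M'$ is the usual direct image of the dual of $\M$, where duals are taken without a shift.
\ee
\end{rmks}

\section{Proof of Theorems \ref{Endo} and \ref{Main}}

We first collect five general lemmas. In the first two, $B$ is a Banach algebra of countable type. They are forms of well-known arguments; compare \cite{Kie} and \cite{Seg}.

\begin{lem}\label{Ghost}
Let $P_0\to P_1\to\cdots\to P_l$ be morphisms of filtered complexes of $B$-modules in $\V$, each filtration having $l$ graded pieces. Suppose that the graded pieces are Banach complexes and that the induced maps between them are compact. Then the $P_i$ are Banach complexes, and $P_0\to P_l$ is compact.
\end{lem}
\begin{proof}
Banach complexes are closed under extensions. Let $P_i'$ be the penultimate step of the filtration of $P_i$, and apply $\kappa$. The map $P_0\to P_1/P_1'$ becomes zero, so $P_0\to P_1$ lifts to $P_1'$. The map $P_1'\to P_l'$ becomes zero by induction on $l$.
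\end{proof}

\begin{lem}\label{Fredholm}
A Banach complex whose identity map is compact is perfect.
\end{lem}
\begin{proof}
Represent it by a complex $(P,\delta)$ of projective Banach modules in degrees $[a,b]$. On $P^b$ we have $1=\delta h+k$ with $k$ compact. Write $k=\beta\gamma+k'$, where $\gamma:P^b\to B^r$, $\beta:B^r\to P^b$ and $\|k'\|<1$. Then $\delta h+\beta\gamma=1-k'$ is invertible, so
\[(\delta,\beta):P^{b-1}\oplus B^r\to P^b\]
is a split surjection. If $a=b$, then $P^b$ is a summand of $B^r$. Otherwise the cone of $\beta:B^r[-b]\to P$ is homotopy equivalent to a complex of projective Banach modules in degrees $[a,b-1]$. This cone is killed by $\kappa$, because $B^r$ and $P$ are. We conclude by induction on $b-a$.
\end{proof}

In mixed characteristic, finiteness of the global dimension of $D_n$ is part of Bode's theorem on Auslander regularity \cite{Bo2}. We give a direct proof of the bound we need.

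\begin{lem}\label{Gldim}
Let $W=\Sp A$ be a chart. For large $n$, the ring $D_n=D_n(W)$ has left and right global dimension at most $2d$.
\end{lem}
\begin{proof}
By transposition it suffices to treat a finitely generated left module $M$. Since $D_n$ is a Noetherian Banach algebra, $M$ is a Banach module of countable type.

The diagonal of $W$ is a regular immersion of codimension $d$, so $A$ has a resolution $R_\bullet$ of length $d$ by finitely generated projective $A\hot A$-modules. It splits as a resolution of one-sided Banach $A$-modules. Hence $R_\bullet\hot_AM$ is a resolution of $M$ of length $d$ by projective Banach $A$-modules. It follows that $D_n\hot_AM$ has projective dimension at most $d$ as a $D_n$-module in $\V$.

The Spencer complex of $M$ is the Koszul complex of the $D_n$-linear operators $P\otimes m\mapsto P\partial_i\otimes m-P\otimes\partial_im$ on $D_n\hot_AM$. If we identify this space with $M\langle\pi^n\xi_1,\dots,\pi^n\xi_d\rangle$, the operators become $\xi_i-\partial_i$. The $\pi^n\partial_i$ commute and are power-bounded on $M$, so the substitution $\xi\mapsto\xi+\partial$ is an automorphism, which turns these operators into the $\xi_i$. Thus the Spencer complex resolves $M$, and $M$ has projective dimension at most $2d$ in $\V$.

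A resolution of $M$ by finite free $D_n$-modules is exact in $\V$. Its $2d$-th syzygy is therefore projective in $\V$, and so is a summand of some $D_n^r$.
\end{proof}

Call a complex $M$ of $\wD(W)$-modules \emph{levelwise perfect} if it has coadmissible cohomology and $M_n:=D_n(W)\Lot_{\wD(W)}M$ is perfect for all large $n$. In this case $M\cong\Rlim M_n$, as one sees on cohomology.

\begin{lem}\label{Ccx}
A complex $\M$ of $\wD_X$-modules is a $\C$-complex if and only if $\M(W)$ is levelwise perfect for every chart $W$ and, for every affinoid subdomain $V\subset W$, the map
\[D_n(V)\Lot_{\wD(W)}\M(W)\to D_n(V)\Lot_{\wD(V)}\M(V)\]
is an isomorphism for large $n$. Being a $\C$-complex is a local property.
\end{lem}
\begin{proof}
If $\M$ is a $\C$-complex, then $H^j(\M(V))=H^j(\M)(V)$ by acyclicity, and the conditions follow from Facts \ref{Facts} and Lemma \ref{Gldim}. Conversely, by flatness the conditions identify the presheaf $V\mapsto H^j(\M(V))$ with $\Loc H^j(\M(W))$, and perfect complexes are bounded.

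For a finite affinoid covering $\{V_i\}$ of $W$ and large $n$, Tate's theorem shows that the alternating \v{C}ech complex of $D_n$ is a bounded resolution of $D_n(W)$. Its terms are flat, so $D_n(W)\to\prod D_n(V_i)$ is faithfully flat. This gives the last assertion.
\end{proof}

\begin{lem}\label{Sections}
Let $\M$ be a $\C$-complex on a chart $W$. Let $\G$ be a $\V$-valued sheaf on $W$ with an action of $\wD$. Suppose that on each affinoid subdomain $V$ it has no higher cohomology, and that $\G(V)$ is a Banach space on which $\wD(V)$ acts continuously. Then
\[\RHom_{\wD}(\M,\G)\cong\RHom_{\wD(W)}(\M(W),\G(W)).\]
\end{lem}
\begin{proof}
For $V'\subset V$, the ring $\wD(V)$ acts on $\G(V')$ through $D_n(V)$ for large $n$. By Lemma \ref{Ccx}, no term of the bar construction \eqref{bar} changes when we replace $\M$ by the presheaf $V\mapsto\wD(V)\Lot_{\wD(W)}\M(W)$. For this presheaf the formula holds by adjunction.
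\end{proof}

\textbf{From here to the end of the proof of Proposition \ref{ES}, $X=\Sp A$ is a chart with fixed coordinates $x$.}

Write $D_n=D_n(X)$. Choose $n_0$ such that $\pi^{n_0|\alpha|}\partial^\alpha/\alpha!\to0$ as operators on $A$, and large enough for the statements about $D_n$ that we use. All indices will be at least $n_0$.

Let $\mathbb{B}_n$ be the $d$-dimensional polydisc of radius $|\pi|^n$, viewed as an additive group. The Taylor expansion $a\mapsto\sum\partial^\alpha(a)y^\alpha/\alpha!$ defines an action $(q,y)\mapsto q+y$ of $\mathbb{B}_n$ on $X$, with $x(q+y)=x(q)+y$. The map $(q,y)\mapsto(q+y,q)$ is a section of the separated \'etale morphism
\[\{(p,q)\in X\times X:|x(p)-x(q)|\le|\pi|^n\}\to X\times\mathbb{B}_n,\quad(p,q)\mapsto(q,x(p)-x(q)).\]
So it identifies $X\times\mathbb{B}_n$ with an affinoid subdomain $\Delta_n$ of $X\times X$.

Let $\Aff(X)$ be the category of affinoids over $X$, with the topology of finite affinoid coverings. Let $u:X_{\fam}\to\Aff(X)$ be the functor $(S,U)\mapsto U$. For $T\in\Aff(X)$, let $T_n\subset X\times T$ be the preimage of $\Delta_n$. Then $T_n\cong T\times\mathbb{B}_n$, and
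\[T[n]:=(T,T_n)\]
is a family of discs with shrinking $T[n+1]$. It is the base change of $X[n]$ along $T\to X$. A family $(S,U)$ is \emph{$n$-saturated} if $U$ is stable under the action of $\mathbb{B}_n$ on the first factor of $X\times S$. These families form full subcategories $\fF_n\subset\fF_{n+1}\subset\cdots$ of $X_{\fam}$, and $T[n]\in\fF_n$.

\begin{lem}\label{Tubes}
\be
\item An affinoid subdomain of $X\times T$ which contains the graph of $T\to X$ contains $T_n$ for large $n$.
\item Every family lies in some $\fF_n$. If $(S,U)\in\fF_n$, then the projection $U\to S$ defines a covering $U[n]\to(S,U)$, and $\O(U)$ is a Banach $D_n$-module.
\item The functor $T\mapsto T[n]$ is left adjoint to $u:\fF_n\to\Aff(X)$.
\ee
\end{lem}
\begin{proof}
(a) In the adic space of $T\times\mathbb{B}_{n_0}$, the complement of the subdomain is closed, hence quasi-compact, and it misses the zero section. So it lies in one of the increasing open sets $\bigcup_i\{|y_i|\ge|\pi|^n\}$.

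(b) Apply (a) with $T=U$ to the preimage of $U\subset X\times S$ in $X\times U$. This preimage contains $U_n$ exactly when $(S,U)$ is $n$-saturated. The resulting action map $U_n=U\times\mathbb{B}_n\to U$ has the zero section. On functions it is the Taylor expansion $\O(U)\to\O(U)\langle y/\pi^n\rangle$, so the operators $\pi^{n|\alpha|}\partial^\alpha/\alpha!$ are uniformly bounded on $\O(U)$.

(c) If $(S,U)\in\fF_n$, a map $T\to S$ sends $T_n$ into $U$ if and only if it sends the graph of $T\to X$ into $U$. Such maps are the $X$-morphisms $T\to U$.
\end{proof}

For a complex $F$ of presheaves of $\sK$-modules we put
\[F_n(T):=F(T[n]),\qquad F_\infty:=\varinjlim F_n.\]
These are complexes of presheaves of $\O$-modules on $\Aff(X)$, and we call $F_\infty$ the \emph{germ} of $F$. By Lemma \ref{Tubes}(c), $F\mapsto F_n$ is left adjoint to $G\mapsto(G\circ u)|_{\fF_n}$, and both functors are exact. By \eqref{bar} and Lemma \ref{Tubes}(b), derived morphisms over $X_{\fam}$ are the derived limit of those over the $\fF_n$. Thus
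\begin{equation}\label{adj}
\begin{split}
\RHom^b_{\fF_n}(F,G\circ u)&=\RHom^b_{\Aff(X)}(F_n,G),\\
\RHom^b_{X_{\fam}}(F,G\circ u)&=\RHom^b_{\Aff(X)}(F_\infty,G),
\end{split}
\end{equation}
where morphisms are $\sK$-linear on the left and $\O$-linear on the right.

\begin{lem}\label{Germs}
\be
\item A morphism which is an isomorphism on germs becomes an isomorphism after sheafification.
\item If a presheaf has zero sheafification, then so does its germ.
\item Let $G$ be a complex of $A$-modules in $\V$. Then $T\mapsto\O(T)\hot_AG$ satisfies descent on $\Aff(X)$, and $\sO\hot_AG$ satisfies descent on $X_{\fam}$.
\ee
\end{lem}
\begin{proof}
(a) Taking germs is exact, so it suffices to consider a presheaf $P$ with $P_\infty=0$. Every section of $P$ over $(S,U)$ then vanishes on one of the coverings $U[n]\to(S,U)$.

(b) Suppose that a section over $T[n]$ vanishes on a covering $\{(S_i,U_i)\}$. There is a finite affinoid covering of $T$, on each member $T'$ of which the zero section $T\to T_n$ lifts to some $U_i$. By Lemma \ref{Tubes}, the natural map $T'[m]\to T[n]$ factors through $(S_i,U_i)$ for large $m$. So the germ of the section vanishes on $T'$.

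(c) The augmented \v{C}ech complex of $\O$ for a finite affinoid covering is exact by Tate's theorem, and hence splits over $K$. This proves the first assertion for $G=A\hot c_0$. It follows for all $G$, because this object generates the derived category and $\mathrm{R}\Gamma(T,-)$ commutes with colimits. By \eqref{adj} and (b), $\sO\hot_AG$ is then right orthogonal to the complexes with acyclic sheafification.
\end{proof}

\begin{prop}\label{Dual}
If $F$ satisfies condition (ii) of Definition \ref{Montel} for $X[n]$, then
\[\RHom^b_{\fF_n}(F,\sO)=\RHom^b_A(F(X[n]),A).\]
If $F\in\mathrm{D}(X_{\fam})$ does so for all large $n$, then $\Rec(F)(X)=\RHom^b_A(F_\infty(X),A)$.
\end{prop}
\begin{proof}
The hypothesis says that $F_n=\O\hot_AF(X[n])$. Since $X$ is the final object of $\Aff(X)$, both formulas follow from \eqref{adj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Endo}]
It is enough to compare sections over a chart. The $A$-module $\sO(X[n])=A\langle y/\pi^n\rangle$ is projective. So $\RHom^b_{\fF_n}(\sO,\sO)$ is concentrated in degree zero by Proposition \ref{Dual}, where it is a ring
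\[E_n\cong\Hom^b_A(A\langle y/\pi^n\rangle,A).\]
The endomorphism attached to a functional $\lambda$ is the Taylor expansion $\O(U)\to\O(U)\langle y/\pi^n\rangle$ followed by the $\O(U)$-linear extension of $\lambda$. In other words, it is $\sum\lambda(y^\alpha)\partial^\alpha/\alpha!$. Therefore
\[E_n=\Big\{\sum a_\alpha\partial^\alpha:a_\alpha\in A,\ \sup_\alpha|\alpha!\,\pi^{-n|\alpha|}a_\alpha|<\infty\Big\},\]
and \eqref{fact} gives inclusions of rings
\begin{equation}\label{interlace}
E_{n+c}\subset D_n\subset E_n.
\end{equation}
Hence $\RHom^b_{X_{\fam}}(\sO,\sO)=\Rlim E_n=\Rlim D_n$. This is $\wD(X)$ by the Mittag-Leffler theorem, since the maps of Banach spaces $D_{n+1}\to D_n$ have dense image.
\end{proof}

We say that $F$ is \emph{finite at level $n$} if $F|_{\fF_n}\cong P\otimes_{D_n}\sO|_{\fF_n}$ for some bounded complex $P$ of finitely generated projective right $D_n$-modules. In this case
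\begin{equation}\label{dualP}
\RHom^b_{\fF_n}(F,\sO)\cong\Hom_{D_n}(P,E_n).
\end{equation}

\begin{lem}\label{Easy}
If $F\in\mathrm{D}(X_{\fam})$ is finite at all large levels, then it is a Montel complex.
\end{lem}
\begin{proof}
For large $n$, the category $\fF_n$ contains a given family of discs $(S,U)$, all its base changes, and its shrinking $(S,U')$. The terms of $P\otimes_{D_n}\sO$ are direct summands of finite powers of $\sO$. Now $\O(U)\cong\O(S)\langle y\rangle$ is projective and commutes with base change, and $\O(S)\langle y\rangle\to\O(S)\langle y/\pi\rangle$ is compact.
\end{proof}

\begin{prop}\label{FF}
If $\M$ is a $\C$-complex, then $\Sol(\M)$ is a Montel complex and $\M\to\Rec\Sol(\M)$ is an isomorphism.
\end{prop}
\begin{proof}
Put $M=\M(X)$. By adjunction and Lemma \ref{Germs}(c) we have $\Sol(\M)(S,U)=\RHom_{\wD}(\M,\G)$, where $\G(V)=\O(U\times_XV)$. So Lemma \ref{Sections} gives
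\begin{equation}\label{solsec}
\Sol(\M)(S,U)\cong\RHom_{\wD(X)}(M,\O(U)),
\end{equation}
naturally in $(S,U)$. On $\fF_n$ this is $\RHom_{D_n}(M_n,\sO)$, and $M_n$ is perfect. Thus $\Sol(\M)$ is finite at level $n$, and it is Montel by Lemma \ref{Easy}. By \eqref{dualP} and \eqref{interlace},
\[\Rec\Sol(\M)(X)=\Rlim\,(E_n\Lot_{\wD(X)}M)=\Rlim M_n=M.\]
The same argument applies to every affinoid subdomain of $X$.
\end{proof}

We turn to the converse of Lemma \ref{Easy}, which is the heart of the proof. We will use only the following weak form of the Montel condition on $F\in\mathrm{D}(X_{\fam})$:
\begin{itemize}
\item[($*$)] there is $m_0$ such that conditions (i)--(iii) of Definition \ref{Montel} hold for $T[m]$ whenever $T\in\Aff(X)$ and $m\ge m_0$.
\end{itemize}

Let $D=\bigoplus_\alpha A\partial^\alpha$ be the algebra of finite order operators, viewed as an algebra in $\V$. We write $\DR$ for the Koszul complex of $d$ commuting derivations, placed in degrees $[0,d]$. For a Banach space $E$ of countable type we have the Poincar\'e lemma
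\begin{equation}\label{Poincare}
E\xrightarrow{\ \sim\ }\varinjlim_m\DR\big(E\langle z_1/\pi^m,\dots,z_d/\pi^m\rangle\big).
\end{equation}
Indeed, by \eqref{fact} the usual homotopy, given by termwise integration, is bounded from the $m$-th complex to the $(m+c)$-th.

The first step writes $F$ as a de Rham complex, without any finiteness. It is a variant of Grothendieck's linearisation; compare the embedding of analytic into algebraic $D$-modules in \cite{RC}.

\begin{prop}\label{deRham}
If $F$ satisfies ($*$), there is a complex $N$ of right $D$-modules in $\V$ such that $F\cong N\hot_D\sO$ as complexes of presheaves of $\sK$-modules.
\end{prop}
\begin{proof}
Let $\sD=\bigoplus_\alpha\sO\partial^\alpha=\sO\hot_AD$ be the presheaf of $\sK$-algebras of relative differential operators. The sectionwise tensor product $P=\sO\hot_{\sK}F$ is a complex of $\sD$-modules. So is the presheaf $H$ of derived sections of its sheafification.

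We compute $H$ as a complex of $\sO$-modules. The unit of the adjunction \eqref{adj} extends to an $\sO$-linear map $\theta:P\to F_\infty\circ u$. On germs at $T$ it is the map
\[\varinjlim_m\ \O(T_m)\hot_{\O(T)}F(T[m])\longrightarrow\varinjlim_m\varinjlim_kF(T_m[k]),\]
where $T_m\subset X\times T$ maps to $X$ by the first projection. Every point of a disc is a centre of it, so $T_m[m]$ is the base change of $T[m]$ along $T_m\to T$. By (ii), the $m$-th term on the left is therefore $F(T_m[m])$. The diagonal $k=m$ is cofinal on the right, so $\theta$ is an isomorphism on germs. Condition (ii) also gives $F_\infty\circ u=\sO\hot_AF_\infty(X)$. By Lemma \ref{Germs}(a) and (c), we conclude that $H\cong\sO\hot_AF_\infty(X)$.

Now $G:=H(\Sp K,X)$ is a complex of left $D$-modules, and we have just shown that the natural $\sD$-linear map $\sD\hot_DG\to H$ is an isomorphism.

By \eqref{Poincare}, $\sK\to\DR(\sO)$ is an isomorphism on germs. Germs commute with tensor products, so the composite $F\to\DR(P)\to\DR(H)$ is an isomorphism on germs as well. Both ends satisfy descent, and hence
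\[F\cong\DR(H)\cong\DR(\sD)\hot_DG.\]
Writing operators with their coefficients on the right, we see that $\DR(\sD)\cong\sO[-d]$, where $D$ acts on the right of $\sO$ by transposition. So we may take $N=G[-d]$, made into a right module by transposition.
\end{proof}

Fix $n$. Let $C_m=\O(\Delta_m)=\sO(X[m])$, and let $p,q:\Delta_m\to X$ be the two projections. The ring $D$ acts on $C_m$ through $p$, whereas $q$ is the projection to the base of the family $X[m]$. Write $\partial_i^p$ and $\partial_i^q$ for the partial derivatives. On the Banach space $C_m\hot_{q,A}D_n$ we have the commuting operators
\[\nabla_i(g\otimes P)=\partial_i^q(g)\otimes P+g\otimes\partial_iP.\]
They commute with the left action of $D$ through $p$ and with the right action of $D_n$. So their Koszul complex
\[Q_m:=\DR(C_m\hot_{q,A}D_n)\]
is a complex of $(D,D_n)$-bimodules.

\begin{lem}\label{Exp}
For $m\ge n+c$ there are maps of complexes of bimodules $D_n\to Q_m$, compatible with the restrictions $Q_m\to Q_{m+1}$, such that $D_n\to\varinjlim Q_m$ is a quasi-isomorphism.
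\end{lem}
\begin{proof}
Put $z=x\circ q-x\circ p$, and use $p$ to identify $C_m$ with $A\langle z/\pi^m\rangle$. This is a subalgebra of the Banach algebra $D_n\langle z/\pi^m\rangle$, in which the $z_i$ are central. In these terms
\[\partial_i^q(g)=\partial g/\partial z_i,\qquad\partial_i^p(g)=[\partial_i,g]-\partial g/\partial z_i.\]
By \eqref{fact}, the series
\[e:=\exp(z_1\partial_1+\cdots+z_d\partial_d)=\sum_\alpha z^\alpha\partial^\alpha/\alpha!\]
converges to a unit of $D_n\langle z/\pi^m\rangle$. For $a\in A$ the Leibniz rule gives $ea=q^*(a)e$. Hence there is a right $D_n$-linear map
\[\Phi:C_m\hot_{q,A}D_n\to D_n\langle z/\pi^m\rangle,\qquad g\otimes P\mapsto geP.\]
It sends $\sum g_\beta\otimes\partial^\beta$ to $(\sum g_\beta\partial^\beta)e$, so it is an isomorphism of Banach spaces. Since $\partial e/\partial z_i=e\partial_i=\partial_ie$, we have
\[\frac{\partial}{\partial z_i}(geP)=\partial_i^q(g)eP+ge\partial_iP,\qquad\partial_i\cdot geP-\frac{\partial}{\partial z_i}(geP)=\partial_i^p(g)eP.\]
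The first formula shows that $\Phi$ identifies $Q_m$ with the de Rham complex of $D_n\langle z/\pi^m\rangle$ in the variables $z$. The second shows that $D$ acts by left multiplication on the subspace $D_n$ of elements independent of $z$. The inclusion of this subspace is the required map, and \eqref{Poincare} finishes the proof.
\end{proof}

\begin{thm}\label{Finite}
If $F$ satisfies ($*$), then it is finite at every level $n\ge n_0$.
\end{thm}
\begin{proof}
Let $N$ be as in Proposition \ref{deRham}, and put $N_n=N\hot_DD_n$. Since $\sO|_{\fF_n}$ is a presheaf of Banach $D_n$-modules, we have $F|_{\fF_n}\cong N_n\hot_{D_n}\sO|_{\fF_n}$. It therefore suffices to show that $N_n$ is a perfect Banach complex.

Let $m$ be large. The stupid filtration of $Q_m$ induces a filtration of $N\hot_DQ_m$ with $d+1$ graded pieces. The $i$-th piece is a sum of $\binom di$ copies of
\begin{equation}\label{graded}
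N\hot_DC_m\hot_{q,A}D_n[-i]\cong F(X[m])\hot_AD_n[-i].
\end{equation}
By (i) and (iii), these are Banach complexes over $D_n$, and their transition maps are compact. By Lemma \ref{Ghost}, $N\hot_DQ_m$ is a Banach complex, and the second arrow in
\[N_n\to N\hot_DQ_m\to N\hot_DQ_{m+d+1}\to\varinjlim_kN\hot_DQ_k\cong N_n\]
is compact. The first arrow and the last isomorphism come from Lemma \ref{Exp}, so the composite is the identity. Thus $N_n$ is a direct summand of a Banach complex, and its identity map is compact. Now apply Lemma \ref{Fredholm}.
\end{proof}

\begin{prop}\label{ES}
If $F$ satisfies ($*$), then $\Rec(F)$ is a $\C$-complex and $F\to\Sol\Rec(F)$ is an isomorphism.
\end{prop}
\begin{proof}
Put $L_n=\RHom^b_{\fF_n}(F,\sO)$ and $M=\Rec(F)(X)=\Rlim L_n$. For an affinoid subdomain $V$, write $E_n(V)$, $L_n(V)$ and $n_0(V)\ge n_0$ for the corresponding objects on $V$. We claim that
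\begin{enumerate}[(1)]
\item $L_n$ is a perfect complex of $E_n$-modules,
\item $E_k(V)\Lot_{E_n}L_n\to L_k(V)$ is an isomorphism for $n_0(V)\le k\le n$,
\item the evaluation map $F|_{\fF_n}\to\RHom_{E_n}(L_n,\sO|_{\fF_n})$ is an isomorphism.
\end{enumerate}
Each statement concerns only $F|_{\fF_n}$, and the complexes of presheaves on $\fF_n$ for which it holds form a thick subcategory. This subcategory contains $\sO|_{\fF_n}$ by the proof of Theorem \ref{Endo}. So the claim follows from Theorem \ref{Finite}.

Using \eqref{interlace}, put $M_n=D_n\Lot_{E_{n+c}}L_{n+c}$. By (1) and (2) these complexes are perfect, and $D_n\Lot_{D_{n+1}}M_{n+1}\cong M_n$. By flatness, each tower $(H^j(M_n))_n$ defines a coadmissible module. The maps $L_{n+c}\to M_n\to L_n$ make it pro-isomorphic to $(H^j(L_n))_n$, so $H^j(M)=\varprojlim H^j(M_n)$. Hence $M$ is levelwise perfect, with $D_n\Lot_{\wD(X)}M\cong M_n$, and (2) gives
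\begin{equation}\label{EM}
E_n\Lot_{\wD(X)}M\cong L_n.
\end{equation}

The same holds on $V$. By (2), the map $M\to\Rec(F)(V)$ therefore becomes an isomorphism after extending scalars to $E_{n+c}(V)$, and hence to $D_n(V)$, for large $n$. The argument applies to any pair of nested affinoid subdomains, so $\Rec(F)$ is a $\C$-complex by Lemma \ref{Ccx}. Finally, \eqref{solsec} and \eqref{EM} identify the restriction of $F\to\Sol\Rec(F)$ to $\fF_n$ with the isomorphism (3).
\end{proof}

Now let $X$ be an arbitrary smooth space again.

\begin{proof}[Proof of Theorem \ref{Main}]
The two functors and the morphisms \eqref{units} commute with restriction to charts, and every family lies over a chart. So the equivalence follows from Propositions \ref{FF} and \ref{ES}. In particular, $F$ is Montel if and only if $\Rec(F)$ is a $\C$-complex and $F\to\Sol\Rec(F)$ is an isomorphism. By Lemma \ref{Ccx}, being Montel is therefore local on $X$.

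(a) We work on a chart; all bounds will depend only on $d$ and on the bounds we start from. If $\M$ is bounded, then so is $\Sol(\M)$, by \eqref{solsec} and Lemma \ref{Gldim}. Conversely, let $F$ be a bounded Montel complex. By Lemma \ref{Germs}(b) and (c), $F_\infty$ has bounded cohomology sheaves and satisfies descent, so $F_\infty(X)$ is bounded. Taking the colimit in \eqref{graded}, we see that $N_n$ is an iterated extension of copies of the complexes $F_\infty(X)\hot_AD_n[-i]$ with $0\le i\le d$. Since $c_0$ is flat, $N_n$ is bounded independently of $n$. By \eqref{dualP} and Lemma \ref{Gldim} the same is true of $L_n$, so $\Rec(F)(X)=\Rlim L_n$ is bounded.

(b) Vector bundles with integrable connection are the coadmissible modules which are coherent over $\O$; see \cite[Theorem B]{AW2} and \cite{Bo1}. Let $\mathcal{E}$ be one, on a chart $X$. By \eqref{solsec} and the Spencer resolution, $\Sol(\mathcal{E})$ is the relative de Rham complex $\DR(\sO\otimes_A\mathcal{E}^\vee(X))$. In particular $\Sol(\O_X)=\DR(\sO)$, which is the sheafification of $\sK$ by \eqref{Poincare}. For large $m$ the Taylor series of the connection converges on $\Delta_m$. It identifies $p^*\mathcal{E}^\vee$ with the bundle $q^*\mathcal{E}^\vee$, carrying the trivial connection along the fibres of $q$. Since $X[m]\to(\Sp K,X)$ is a covering, $\Sol(\mathcal{E})$ is a local system.

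Conversely, let $F$ be a local system. As in the proof of Lemma \ref{Germs}(b), after shrinking $X$ to a chart we may assume that $F$ is isomorphic to $\Sol(\O_X)^r$ over some $X[m]$. Then $F$ satisfies ($*$) and $F_\infty\cong\O^r$. By Proposition \ref{ES}, $F=\Sol(\M)$ for a $\C$-complex $\M$, and by Proposition \ref{Dual} the underlying complex of $\O$-modules of $\M$ is $\O^r$.
\end{proof}

\section{Proof of Theorem \ref{Proper}}

We follow Kiehl's method \cite{Kie}, which was first adapted to coadmissible modules by Bode \cite{Bo3}. By Theorem \ref{Main} it suffices to consider $\mathrm{R}f_*\Sol(\M)$, and we may work locally on $Y$.

By the definition of properness, we may assume that $Y=\Sp B$ is a chart and that $X$ has a finite affinoid covering $\{W_i\}$ with the following property. There are closed immersions $(f,t_i):W_i\to Y\times\mathbb{D}^{k_i}$ such that the subdomains $W_i(r)=\{|t_i|\le r\}$ still cover $X$ for some $r=r_0<1$. All radii are taken in $|K^\times|^{\mathbb{Q}}$.

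We may also assume that the $W_i$ are charts. Indeed, each Berkovich point of $W_i(r_0)$ has a neighbourhood in $W_i$ which is a chart. By \cite[\S2.5]{Ber} the point lies in the relative interior of this chart over $Y$. It therefore has a neighbourhood $\{|t|\le r\}$ with $r<1$, for a suitable closed immersion $(f,t)$ of the chart. By compactness, finitely many of these neighbourhoods suffice.

For a non-empty set $I$ of indices and $r_0\le r\le1$, put $W_I(r)=\bigcap_{i\in I}W_i(r)$ and $W_I=W_I(1)$. Fix a large $n$, and let $D_n=D_n(Y)$. Let $\T_n$ be the sheaf on $X$ given on charts by
\[\T_n(V)=\O(V)\hot_BD_n.\]
It is a sheaf of Banach right $D_n$-modules, acyclic on charts by Tate's theorem. Vector fields act on it by the chain rule. They act by bounded operators, so $\wD_X$ acts too.

\begin{lem}\label{Transfer}
Each $\T_n(W_I(r))$ is a Banach complex over $D_n$, and the restriction $\T_n(W_I(r))\to\T_n(W_I(r'))$ is compact for $r'<r$.
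\end{lem}
\begin{proof}
Since $f$ is separated, $t=(t_i)_{i\in I}$ embeds $W_I$ as a closed subspace of a polydisc over $Y$. The ring $B\langle t\rangle$ is regular, so $\O(W_I)$ has a finite resolution by finitely generated projective $B\langle t\rangle$-modules. Tensoring with the flat algebra $B\langle t/r\rangle$ gives a resolution of $\O(W_I(r))$ by projective Banach $B$-modules. The maps between these resolutions are termwise compact, because $B\langle t/r\rangle\to B\langle t/r'\rangle$ is compact. Now extend scalars to $D_n$.
\end{proof}

\begin{prop}\label{Tperf}
$P_n:=\RHom_{\wD_X}(\M,\T_n)$ is a perfect Banach complex of right $D_n$-modules.
\end{prop}
\begin{proof}
Choose coordinates on $W_I$. For large $m$, translation by $\mathbb{B}_m$ changes each component of $t$ by at most $r_0$, so it preserves every $W_I(r)$. Hence the coordinate vector fields act on the spaces $\O(W_I(r))$, with their supremum norms, by operators bounded independently of $r$. By the chain rule the same holds for $\T_n(W_I(r))$. After increasing $m$, the single algebra $D_m(W_I)$ thus acts on all the $\T_n(W_I(r))$.

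Let $J_I$ be a bounded complex of finitely generated projective modules representing $D_m(W_I)\Lot_{\wD(W_I)}\M(W_I)$. By Lemma \ref{Sections}, for each $r$ the complex $P_n$ is the total complex of the finite \v{C}ech diagram with entries
\begin{equation}\label{Cech}
\Hom_{D_m(W_I)}\big(J_I,\T_n(W_I(r))\big).
\end{equation}
Any interval $[r',r]$ can be subdivided into as many steps as we please. So Lemmas \ref{Transfer} and \ref{Ghost}, applied to the stupid filtration of $J_I$, show that the entries \eqref{Cech} are Banach complexes and that restriction from $r$ to any $r'<r$ is compact on them. Apply Lemma \ref{Ghost} once more, to the filtration by $|I|$. We find that $P_n$ is a Banach complex and that restriction from $1$ to $r_0$ is compact on the total complexes. This restriction is the identity of $P_n$, so $P_n$ is perfect by Lemma \ref{Fredholm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Proper}]
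Let $(S,U)$ be an $n$-saturated family in $Y$, and let $V$ be a chart of $X$. We claim that
\begin{equation}\label{Tor}
\T_n(V)\hot_{D_n}\O(U)=\O(V)\hot_B\O(U)\cong\O(V\times_YU).
\end{equation}
Let $R_\bullet$ be a bimodule resolution of $B$ as in the proof of Lemma \ref{Gldim}. Then $\O(V)\hot_BR_\bullet$ resolves the functions on the graph of $f|_V$ by finitely generated projective $\O(V\times Y)$-modules. The middle term of \eqref{Tor} is the pullback of this resolution along $V\times U\to V\times Y$. This morphism is flat, being an open immersion followed by a projection, and the claim follows.

By the chain rule, \eqref{Tor} is $\wD(V)$-linear. So we obtain a map
\[P_n\hot_{D_n}\O(U)\to\Sol(\M)(S,X\times_YU),\]
natural in $(S,U)$. It is an isomorphism on each entry \eqref{Cech} with $r=1$, and hence is an isomorphism. By Proposition \ref{Tperf}, $\mathrm{R}f_*\Sol(\M)$ is finite at level $n$ for all large $n$. It is therefore Montel by Lemma \ref{Easy}, and Theorem \ref{Main} provides $\M'$.

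Finally, \eqref{EM} and \eqref{dualP} at level $n+c$ show that $D_n\Lot_{\wD(Y)}\M'(Y)$ is dual to $P_{n+c}\hot_{D_{n+c}}D_n$. The latter complex is $P_n$, by \eqref{Cech} and because $\T_{n+c}(V)\hot_{D_{n+c}}D_n=\T_n(V)$. This is the stated formula.
\end{proof}

\section{Conclusions and outlook}

Theorem \ref{Main} turns coadmissibility into a property of sheaves, and this raises several questions which we have not addressed. One would like to know which Montel complexes correspond to the holonomic complexes of \cite{Bo4}. The six functor formalism on the analytic de Rham stack \cite{RC} has a finiteness notion of its own, that of a smooth object, and it is natural to ask whether it agrees with the Montel condition. A comparison of $X_{\fam}$ with the pro-\'etale site might lead to a description of the image of Wiersig's functor. Lastly, the site of families makes sense for singular spaces and for spaces with an action of a $p$-adic Lie group. There a compactness condition could serve as a definition of coadmissibility, or as a criterion for it.

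\end{document}
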